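\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title[Partial Data Calder\'on Problem for Integrable Potentials]
{Partial Data Calder\'on Problem for Integrable Potentials and Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tzou proved that partial boundary data determine an $L^{n/2}$ potential on an admissible manifold of dimension $n\geq 3$. We prove the same for every complex $L^1$ potential whose Dirichlet problem is well posed. This is the whole Lebesgue range, since uniqueness fails in weak $L^1$. In Euclidean space we go further and obtain the theorem of Kenig-Sj\"ostrand-Uhlmann for all finite measures which do not charge sets of capacity zero, again assuming only well-posedness. The main tool is a Green's function for the conjugated Laplacian, built by reflection, which can be compared with the ordinary Dirichlet Green's function up to errors of small norm or small rank.
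\end{abstract}

\maketitle

\section{Introduction}

Bukhgeim-Uhlmann \cite{BukUhl} and Kenig-Sj\"ostrand-Uhlmann \cite{ksu} showed that a bounded potential $q$ is determined by measurements on parts of the boundary. Tzou \cite{Tzou}, following joint work with Chung \cite{ChuTzo}, extended the theorem of \cite{ksu} to $q\in L^{n/2}$ on the admissible manifolds of \cite{dksu}. The exponent $n/2$ is the limit of unique continuation for $\Delta+q$, which holds in $L^{n/2}$ \cite{JerKen} and fails in every $L^p$ with $p<n/2$ \cite{KocTat}.

We show that the limit for the inverse problem is $L^1$, in every dimension $n\geq3$. No sign condition or form bound on the potential is needed.

Let $(M_0,g_0)$ be a closed manifold of dimension $n-1\geq 2$. Give $M=\R\times M_0$ a conformally transversally anisotropic (CTA) metric $g=c\,(dy_1^2\oplus g_0)$, with $c>0$ smooth, and let $\Delta_g$ be its nonnegative Laplacian. Let $\Om\subset M$ be a bounded smooth domain with inward unit normal $\nu$. Fix compact sets
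\[
\Gamma_\pm\subset\{y\in\partial\Om\mid \pm g(\partial_{y_1},\nu(y))>0\},
\]
and put $\Gamma_D=\partial\Om\setminus\Gamma_+$ and $\Gamma_N=\partial\Om\setminus\Gamma_-$.

By a \emph{potential} we mean a finite complex Borel measure $q$ on $\Om$ such that $|q|$ vanishes on sets of $H^1$ capacity zero. A function $q\in L^1(\Om)$ is identified with $q\,dV_g$. Elements of $H^1(\Om)$ are taken quasi-continuous, so they are defined $|q|$-almost everywhere. The energy form and its natural Hilbert space are
\[
\cE_q(u,v)=\int_\Om g(du,dv)\,dV_g+\int_\Om uv\,dq,\qquad V_q=H^1_0(\Om)\cap L^2(|q|).
\]
We call $q$ \emph{well posed} if $\cE_q$ induces an isomorphism $\Delta_g+q:V_q\to V_q'$. For $q\in L^{n/2}$ this is the usual assumption that $0$ is not a Dirichlet eigenvalue. It holds for every $q\geq0$. If $q$ is well posed and $f\in C^1(\partial\Om)$ has the extension $\tilde f\in C^1(\overline\Om)$, there is a unique $u_f\in\tilde f+V_q$ with $\cE_q(u_f,v)=0$ for all $v\in V_q$. The Dirichlet-Neumann map is defined by $\langle\Lambda_qf,k\rangle=\cE_q(u_f,\tilde k)$. This form does not depend on the extensions and is continuous on $C^1(\partial\Om)\times C^1(\partial\Om)$.

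Suppose that $\overline\Om\subset\R\times\Om_0$ for a smooth domain $\Om_0\subset M_0$. For a unit vector $\rho$ over $\Om_0$, let $\gamma_\rho$ be its geodesic and $I_\rho$ the component of $0$ in $\{t\mid\gamma_\rho(t)\in\Om_0\}$. We say that $\Om_0$ has \emph{injective ray transform} if $\varphi=0$ is the only compactly supported $\varphi\in L^1(\Om_0)$ such that $\int_{I_\rho}\varphi(\gamma_\rho(t))\,dt=0$ for almost every $\rho$ with $I_\rho$ bounded. Simple domains have this property: the normal operator is elliptic, so such a $\varphi$ is smooth, and the transform is injective on smooth functions (see \cite[Section 5]{DosKenSal}). By \cite{Gui}, the same argument applies to negatively curved domains with strictly convex boundary, which may contain trapped geodesics.

\begin{theorem}\label{main}
Let $\Om_0$ be simple or, more generally, have injective ray transform. Let $q_1,q_2\in L^1(\Om)$ be well posed. If
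\begin{equation}\label{data}
\Lambda_{q_1}f\mid_{\Gamma_N}=\Lambda_{q_2}f\mid_{\Gamma_N}
\end{equation}
for all $f\in C_0^\infty(\Gamma_D)$, or only for all $f$ in a subspace of finite codimension, then $q_1=q_2$.
\end{theorem}

This contains \cite[Theorem 1.1]{Tzou}. Earlier results on CTA manifolds include full data uniqueness for $L^{n/2}$ potentials \cite{DosKenSal} and, for continuous potentials, partial data uniqueness \cite{KenSal} and the passage from simplicity to injectivity of the ray transform \cite{DKLS}.

In Euclidean space the pole of the weight $\log|z-z_0|$ can be moved, and this lets us recover singular measures as well.

\begin{theorem}\label{euclid}
Let $\Om\subset\R^n$, $n\geq3$, be a bounded smooth domain and let $z_0$ lie outside the convex hull of $\overline\Om$. Define $\Gamma_D$ and $\Gamma_N$ from compact sets $\Gamma_\pm\subset\{z\in\partial\Om\mid\pm\nu(z)\cdot(z-z_0)>0\}$. Let $q_1,q_2$ be well posed finite complex measures which do not charge sets of capacity zero. If \eqref{data} holds on a subspace of finite codimension in $C_0^\infty(\Gamma_D)$, then $q_1=q_2$.
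\end{theorem}

The capacity condition is what makes $\cE_q$ meaningful. Finiteness of the mass cannot be relaxed in either theorem, for an elementary reason.

\begin{prop}\label{sharp}
Let $\omega:(0,1)\to[0,\infty)$ be decreasing and not integrable, and let $B\subset\subset\Om$ be a small geodesic ball. Then $q_1={\bf 1}_B\,\omega(\operatorname{dist}(\cdot,\partial B))$ and $q_2=q_1+{\bf 1}_B$ have well posed Dirichlet problems and the same full Dirichlet-Neumann map. In particular, taking $\omega(s)=1/s$, uniqueness fails in weak $L^1$.
\end{prop}

For full data in $\R^n$, some potentials outside $L^{n/2}$ were treated in \cite{Cha} (small in a Fefferman-Phong class) and \cite{Bom} (Kato class, $n=3$). More recently, the smooth problem has been solved for arbitrary metrics and an arbitrary boundary patch \cite{OpenAI,Local}. See \cite{FeiKru} for another proof in $\R^n$ and for references on bounded potentials. Those results need less geometry than ours, but their proofs rest on unique continuation. We do not settle whether an arbitrary patch suffices for $L^1$ potentials.

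Our starting point is an idea of Chen-Jiang-Liu-Tao \cite{CJLT}, introduced for rough conductivities with full data in $\R^n$. At frequency $\tau$ there are about $\tau^{n-2}$ independent harmonic complex geometrical optics (CGO) solutions with a given weight. It is enough to correct those in a subspace of codimension $o(\tau^{n-2})$, and then to take traces. To carry this out with boundary conditions and with potentials which are not form bounded, we need a new description of the Dirichlet Green's function of \cite{Tzou}.

Assume $c=1$ and write $\Delta_\pm=e^{\mp\tau y_1}\Delta_ge^{\pm\tau y_1}$. Give $H^1_0(\Om)$ the norm $\|du\|_{L^2}$, so that the Dirichlet Laplacian $\Delta_D:H^1_0\to H^{-1}$ is an isometry. \emph{Faint} families of operators are defined in Section \ref{calculus}. They take values in $C^1(\overline\Om)$, and as maps into any $L^2(|q|)$ they have small norm modulo rank $o(\tau^{n-2})$.

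\begin{prop}\label{green}
Let $\epsilon>0$. For large $\tau$ there are operators $G_\pm:H^{-1}(\Om)\to H^1(\Om)$ with $\Delta_\pm G_\pm=Id$ and
\[
G_\pm=R_\pm+Y_\pm Z_\pm^t,\qquad \|R_\pm-\Delta_D^{-1}\|_{H^{-1}\to H^1_0}\leq\epsilon,
\]
where $Y_\pm$ and $Z_\pm$ are faint. The functions in the range of $Z_\pm$ vanish on $\partial\Om$, and those in the range of $Y_\pm$ vanish on a fixed neighbourhood of $\Gamma_\pm$ in $\partial\Om$.
\end{prop}

Well-posedness controls the term $R_\pm$, and finiteness of the mass controls $Y_\pm Z_\pm^t$. In place of the parabolic flow used in \cite{Tzou}, we obtain the boundary condition from a reflection. Exact reflections in planes and spheres were used by Isakov \cite{Isa}; here the reflection is only approximate, and the weight makes its error small.

Section \ref{calculus} sets up the counting of ranks. Section \ref{reflection} estimates the reflection, and Section \ref{greensection} proves Proposition \ref{green}. The CGO solutions are built in Section \ref{cgo}, and the remaining results are proved in Section \ref{proofs}.

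\section{Elementary Calculus of Negligible Operators}\label{calculus}

We may assume that $c=1$, and we then write $\Delta=\Delta_g$ and $\partial_1=\partial_{y_1}$. Indeed, the substitution $u=c^{-(n-2)/4}\tilde u$ turns $\cE_q$ into the energy form of the product metric with potential
\begin{equation}\label{conformal}
\tilde q=c^{-(n-2)/2}q+q_c\,dV,
\end{equation}
plus a boundary term. The smooth function $q_c$ and the boundary term do not depend on $q$, so well-posedness and \eqref{data} are preserved.

Operators depend on a large parameter $\tau$, and constants $C$ do not. The pairings $\langle\cdot,\cdot\rangle$ are bilinear, and $A^t$ is the corresponding transpose.

\subsection{Approximate Rank}
For a bounded operator $A$ between Hilbert spaces and $s>0$, let
\[
\rk_sA=\inf\{\operatorname{rank}A'\mid\|A-A'\|\leq s\}.
\]
Both $\rk_{s+s'}(A+B)$ and $\rk_{ss'}(AB)$ are at most $\rk_sA+\rk_{s'}B$. Also $\rk_sA^t=\rk_sA\leq s^{-2}\|A\|_{\HS}^2$, where $\|\cdot\|_{\HS}$ is the Hilbert-Schmidt norm. A family $A=A_\tau$, acting on spaces which may depend on $\tau$, is called
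\begin{align*}
\text{\emph{negligible}}&\quad\text{if }\ \rk_sA=o(\tau^{n-2})\text{ for every }s>0,\\
\text{\emph{tame}}&\quad\text{if }\ \lim_{s\to\infty}\limsup_{\tau\to\infty}\tau^{2-n}\rk_sA=0.
\end{align*}
The inequalities above give the following rules.
\begin{enumerate}
\item[(N1)] A family is tame if it is negligible, or uniformly bounded, or has $\|A\|_{\HS}^2=O(\tau^{n-2})$. A family of rank $o(\tau^{n-2})$ is negligible. So is a fixed compact operator, since $n\geq3$.
\item[(N2)] Both classes are stable under sums and transposition. A product of tame families is tame, and it is negligible if one factor is.
\item[(N3)] Suppose that for every $\delta>0$ we can write $A=A'+A''$ with $A'$ negligible and $\|A''\|_{\HS}^2\leq\delta\tau^{n-2}$ for large $\tau$. Then $A$ is negligible.
\item[(N4)] If $N$ and $(Id+N)A$ are negligible, so is $A$.
\end{enumerate}
For (N4), write $N=N'+N''$ with $\|N'\|\leq\frac12$ and $\operatorname{rank}N''=o(\tau^{n-2})$. Then $A=(Id+N')^{-1}\big((Id+N)A-N''A\big)$.

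\subsection{Spread and Faint Families}
We first recall a standard fact from potential theory.

\begin{lemma}\label{kato}
Let $q$ be a potential and $\delta>0$. There is a compact $K\subset\Om$ such that $|q|(\Om\setminus K)<\delta$, the function $\int_K\operatorname{dist}(\cdot,z)^{2-n}\,d|q|(z)$ is bounded, and the restriction $H^1(\Om)\to L^2(K,|q|)$ is compact.
\end{lemma}

\begin{proof}
The Newtonian potential of a finite measure is finite outside a set of capacity zero. Hence $\int_{B(y,s)}\operatorname{dist}(y,z)^{2-n}d|q|(z)\to0$ as $s\to0$ for $|q|$-almost every $y$. By Egorov's theorem the convergence is uniform on a compact $K$ with $|q|(\Om\setminus K)<\delta$. If $y^*$ is a point of $K$ nearest to $y$, then $\operatorname{dist}(y^*,z)\leq2\operatorname{dist}(y,z)$ for $z\in K$. So the integrals over $K\cap B(y,s)$ tend to zero uniformly in all $y$. That is, ${\bf 1}_K|q|$ is a Kato measure. Such a measure satisfies $\int_K|u|^2d|q|\leq\eta\|u\|_{H^1}^2+C_\eta\|u\|^2_{L^2}$ for every $\eta>0$ \cite{StoVoi}, and compactness follows from Rellich's theorem.
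\end{proof}

Let $Y:\cH\to C^1(\overline\Om)$ be a family of bounded operators on Hilbert spaces $\cH=\cH_\tau$, and let $|Y|(y)$ be the norm of the functional $\phi\mapsto(Y\phi)(y)$. We call $Y$ \emph{spread} if $\sup_y|Y|(y)\leq C\tau^{(n-2)/2}$. We call it \emph{faint} if it is spread and, for every potential $q$, negligible as a map into $L^2(|q|)$. For $u\in L^2(|q|)$, we write $qu$ for the functional $v\mapsto\int uv\,dq$, and $Y^t(qu)$ for the functional $\phi\mapsto\int u\,Y\phi\,dq$ on $\cH$.

\begin{lemma}\label{spread}
Let $Y$ be spread and let $q$ be a potential.
\begin{enumerate}
\item[(a)] The maps $Y:\cH\to L^2(|q|)$ and $L^2(|q|)\ni u\mapsto Y^t(qu)$ are tame. Both are negligible if $Y$ is faint.
\item[(b)] The map $qY:\cH\to V_q'$ is negligible.
\item[(c)] If $|Y|(y)=o(\tau^{(n-2)/2})$ for each $y\in\Om$, then $Y$ is faint.
\item[(d)] Suppose that for every $\delta>0$ we have $Y=Y'+Y''$, with $Y'$ bounded into $H^1(\Om)$ uniformly in $\tau$ and $|Y''|\leq\delta\tau^{(n-2)/2}$. Then $Y$ is faint.
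\end{enumerate}
\end{lemma}

\begin{proof}
For every finite positive measure $\mu$,
\begin{equation}\label{hs}
\|Y\|^2_{\HS(\cH,L^2(\mu))}=\int|Y|^2\,d\mu\leq C\tau^{n-2}\mu(\Om).
\end{equation}
This gives (a), because the second map is the transpose of the first composed with multiplication by $dq/d|q|$. It gives (c) by dominated convergence.

Now take $K$ from Lemma \ref{kato}. The map ${\bf 1}_KqY$ is a tame family followed by a fixed compact operator $L^2(K,|q|)\to V_q'$, so it is negligible. The rest of $qY$ has squared Hilbert-Schmidt norm at most $C\delta\tau^{n-2}$, and (N3) proves (b). In (d), the family $Y'$ is negligible into $L^2(K,|q|)$ by compactness. We bound ${\bf 1}_{\Om\setminus K}Y'$ and $Y''$ by \eqref{hs} and apply (N3) again.
\end{proof}

\section{Reflection Across the Boundary}\label{reflection}

In this section and the next we treat $\Delta_+=\Delta-2\tau\partial_1-\tau^2$. The other sign follows by reversing $y_1$. After a translation, $\overline\Om\subset M_L:=(0,L)\times M_0$. Fix $r=n+1$, so that $r\geq4$ and $W^{2,r}(\Om)\subset C^1(\overline\Om)$. On $\Om$ or on $M_L$ we use the norms
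\[
\|F\|_X=\|F\|_{L^2}+\tau^{\frac nr-\frac n2}\|F\|_{L^r},\qquad\|v\|_{H^1_\tau}=\tau\|v\|_{L^2}+\|dv\|_{L^2}.
\]

Let $(s,x)$, $x\in\partial\Om$, be boundary normal coordinates with $s>0$ in $\Om$, and let $\sigma(s,x)=(-s,x)$. On $\Gamma_+$ we have $\partial_1s=\partial_sy_1=g(\partial_1,\nu)>0$. So there are $c_0>0$ and a $\sigma$-invariant neighbourhood $\cO\subset\subset M_L$ of $\Gamma_+$ such that
\[
\partial_1s\geq c_0\ \text{ near }\overline\cO,\qquad\varphi:=y_1-y_1\circ\sigma\geq2c_0s\ \text{ in }\cO\cap\Om.
\]
Choose $\theta\in C_0^\infty(\cO)$ equal to $1$ near $\Gamma_+$. For a function $v$ on $M_L$ define, on $\Om$,
\[
\cR v=\theta e^{-\tau\varphi}\,v\circ\sigma,\qquad\cK v=\Delta_+\cR v-\cR\Delta_+v.
\]
The operator $\cR$ is uniformly bounded in the norms of $L^\infty$ and $H^1_\tau$. The trace of $v-\cR v$ on $\partial\Om$ is $(1-\theta)v$, which vanishes near $\Gamma_+$.

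\begin{lemma}\label{pointwise}
For $v\in W^{2,r}(M_L)$ the function $\cK v$ vanishes outside $\cO$, and
\[
|\cK v|\leq Ce^{-c_0\tau s}\sum_{j=0}^2\tau^{1-j}|\nabla^jv|\circ\sigma.
\]
\end{lemma}

\begin{proof}
Since $\Delta_g(u\circ\sigma)=(\Delta_{\sigma^*g}u)\circ\sigma$, we have
\[
\Delta_+(e^{-\tau\varphi}v\circ\sigma)=e^{-\tau\varphi}\big(\Delta_+v+e^{-\tau y_1}(\Delta_{\sigma^*g}-\Delta_g)e^{\tau y_1}v\big)\circ\sigma.
\]
In normal coordinates $g=ds^2+k(s)$ and $\sigma^*g=ds^2+k(-s)$. Thus the second order coefficients of $\Delta_{\sigma^*g}-\Delta_g$ are $O(|s|)$. The term containing this operator is therefore at most $C(1+\tau s)e^{-2c_0\tau s}\sum_j\tau^{1-j}|\nabla^jv|\circ\sigma$. The commutator $[\Delta_+,\theta]$ contributes at most $Ce^{-2c_0\tau s}(\tau|v|+|\nabla v|)\circ\sigma$.
\end{proof}

The error lives in a layer of width $1/\tau$ transversal to $\partial_1$. It is therefore smaller for functions which vary slowly in $y_1$.

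\begin{lemma}\label{layer}
Let $1\leq m\leq\tau$ and $v\in C^\infty(M_L)$. Suppose that both $w=v$ and $w=\tau^{-2}\Delta v$ satisfy
\[
\|w\|_{L^2}\leq1,\qquad\|\partial_1w\|_{L^2}\leq m,\qquad\|w\|_{L^\infty}\leq m\tau^{(n-2)/2}.
\]
Then $\|\cK v\|_X\leq C(m\tau)^{1/2}$.
\end{lemma}

\begin{proof}
By H\"older's inequality, $\tau^{\frac nr-\frac n2}\|w\|_{L^r}\leq(m/\tau)^{1-2/r}\leq(m/\tau)^{1/2}$. Take a cylinder $I\times M_0\subset\subset M_L$ containing $\overline\cO$. On it, interior elliptic estimates for $v$ and $\partial_1v$ show that $v_j=\tau^{-j}\nabla^jv$, $0\leq j\leq2$, satisfies
\[
\|v_j\|_{L^2}\leq C,\qquad\|\partial_1v_j\|_{L^2}\leq Cm,\qquad\tau^{\frac nr-\frac n2}\|v_j\|_{L^r}\leq C(m/\tau)^{1/2}.
\]
With Lemma \ref{pointwise}, the last inequality bounds the $L^r$ part of $\|\cK v\|_X$.

Next cover $\overline\cO$ by finitely many products of an interval and an open subset of $M_0$ on which $\partial_1s\geq c_0$. This shows that $\int{\bf 1}_\cO\, e^{-2c_0\tau|s|}dy_1\leq C/\tau$ for every $y'\in M_0$. Moreover
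\[
\sup_{y_1\in I}|v_j(y_1,y')|^2\leq C\int_I|v_j|\big(|v_j|+|\partial_1v_j|\big)\,dy_1.
\]
Multiplying and integrating in $y'$ gives $\int_\cO e^{-2c_0\tau|s|}|v_j|^2\leq Cm/\tau$. By Lemma \ref{pointwise}, $\|\cK v\|_{L^2}^2\leq Cm\tau$.
\end{proof}

\section{Dirichlet Green's Function}\label{greensection}

Let $P=\sqrt{\Delta_{g_0}}$, and let $(e_j)$ be a real orthonormal basis of $L^2(M_0)$ with $Pe_j=\lambda_je_j$. We use H\"ormander's bound \cite{Hor}
\begin{equation}\label{weyl}
\sum_{\lambda\leq\lambda_j\leq\lambda+1}|e_j(y')|^2\leq C(1+\lambda)^{n-2},\qquad\lambda\geq0,\ y'\in M_0.
\end{equation}

\subsection{A First Right Inverse}
We start from an eigenfunction expansion as in \cite{KenSalUhl}, on a shifted lattice as in \cite{Hah}. The functions $e^{i\xi y_1}e_j(y')$ with $\xi\in\frac{2\pi}L(\mathbb Z+\frac12)$ form an orthogonal basis of $L^2(M_L)$. They extend to the closed manifold $(\R/2L\mathbb Z)\times M_0$, where elliptic estimates apply. On them $\Delta_+$ acts as multiplication by
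\[
p=(\lambda_j-\tau-i\xi)(\lambda_j+\tau+i\xi).
\]
Put $\mu=|\lambda_j-\tau-i\xi|\geq\pi/L$, and let $G^0$ be the multiplier $1/p$. Functions on $\Om$ are extended by zero to $M_L$ before a multiplier is applied.

From now on $m$ runs over the powers of two in $[1,\tau]$. Let $\Pi_1$ project onto the modes with $\mu<2$, and for $m\geq2$ let $\Pi_m$ project onto those with $m\leq\mu<2m$. Set $\Pi_\infty=Id-\sum_m\Pi_m$.

The modes of $\Pi_m$ have $|p|\geq m\tau/C$. They involve $O(m)$ values of $\xi$ and $O(m)$ unit intervals of $\lambda_j\leq3\tau$. So \eqref{weyl} and Lemma \ref{layer} give, for $v=\Pi_mv$ with $\|v\|_{L^2}\leq1$,
\begin{equation}\label{low}
\|v\|_{H^1_\tau}\leq C\tau,\qquad\|v\|_{L^\infty}\leq Cm\tau^{\frac{n-2}2},\qquad\|\cK v\|_X\leq C(m\tau)^{1/2}.
\end{equation}

The modes of $\Pi_\infty$ have $|p|\geq(\tau^2+\xi^2+\lambda_j^2)/3$. Let $v=G^0\Pi_\infty F$ with $\|F\|_X\leq1$. Then $\|\nabla^jv\|_{L^2}\leq C\tau^{j-2}$ for $j\leq2$. By the $L^\infty$ bound in \eqref{low}, $\Delta_+v=F-\sum_m\Pi_mF$ is bounded in $X$. The Gagliardo-Nirenberg inequality gives
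\[
\tau\|\nabla v\|_{L^r}+\tau^2\|v\|_{L^r}\leq\eta\|v\|_{W^{2,r}}+C_\eta\tau^{2+\frac n2-\frac nr}\|v\|_{L^2},\qquad\eta>0.
\]
Combining this with the $W^{2,r}$ estimate for $\Delta$, we find $\|\nabla^jv\|_X\leq C\tau^{j-2}$ for $j\leq2$. Sobolev embedding and Lemma \ref{pointwise} now give
\begin{equation}\label{high}
\|v\|_{H^1_\tau}\leq C\tau^{-1},\qquad\|v\|_{L^\infty}\leq C\tau^{\frac{n-4}2},\qquad\|\cK v\|_X\leq C\tau^{-1}.
\end{equation}
Summing over $m$, we obtain for $\|F\|_X\leq1$
\begin{equation}\label{total}
\|G^0F\|_{H^1_\tau}\leq C,\qquad\|G^0F\|_{L^\infty}\leq C\tau^{\frac{n-4}2}\log\tau,\qquad\|\cK G^0F\|_X\leq C\tau^{-1/2}.
\end{equation}

If $F$ vanishes outside $\Om$ then $\cR F=0$, so $\Delta_+(Id-\cR)G^0F=F-\cK G^0F$ in $\Om$. For large $\tau$, a Neumann series in $X$ therefore defines a right inverse of $\Delta_+$,
\[
G^1=(Id-\cR)G^0(Id-\cK G^0)^{-1}:L^r(\Om)\to W^{2,r}(\Om).
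\]
It obeys the first two bounds in \eqref{total}. Define
\begin{equation}\label{defB}
\cB v=v-\cR v+G^1\cK v,\qquad\cB:W^{2,r}(M_L)\to W^{2,r}(\Om).
\end{equation}

\begin{lemma}\label{corrector}
We have $G^1=\cB G^0$ and $\Delta_+\cB v=(Id-\cR)\Delta_+v$. The trace of $\cB v$ vanishes where $\theta=1$. For the functions $v$ in \eqref{low} and \eqref{high}, $\cB v$ obeys the same $H^1_\tau$ and $L^\infty$ bounds as $v$.
\end{lemma}

\begin{proof}
The identities and the boundary condition follow from the definitions. The bounds hold for $\cR v$. For $G^1\cK v$ they follow from \eqref{total} and the bounds on $\|\cK v\|_X$, since $1\leq m\leq\tau$ and $\tau^{-1/2}\log\tau\leq C$.
\end{proof}

\subsection{Proof of Proposition \ref{green}}
We replace $G^1$ at high frequencies by a Dirichlet resolvent. The operator $\Delta_++2\tau^2=\Delta-2\tau\partial_1+\tau^2$ is coercive on $H^1_0(\Om)$: the real part of its Hermitian form is $\|du\|_{L^2}^2+\tau^2\|u\|_{L^2}^2$. Let $A_0$ be its inverse and put $S=2\tau^2A_0$. Then $\Delta_+A_0=Id-S$, and
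\begin{equation}\label{resolvent}
\|A_0\|_{H^{-1}\to H^1_\tau}\leq C,\qquad\|A_0\|_{L^2\to H^1_\tau}\leq C\tau^{-1}.
\end{equation}
Coercivity, the maximum principle and interpolation give $\|S\|_{L^a\to L^a}\leq2$ for $2\leq a\leq\infty$. For $a<\infty$, the elliptic estimate for the Dirichlet Laplacian then gives $\|S\|_{L^a\to W^{2,a}}\leq C\tau^2$. By the Gagliardo-Nirenberg inequality, $\|S\|_{L^a\to L^b}\leq C\tau^{n/a-n/b}$ when $0\leq1/a-1/b\leq1/n$. Iterating,
\begin{equation}\label{smoothing}
S^n:L^2\to C^1(\overline\Om),\qquad\|S^n\|_{L^2\to L^\infty}\leq C\tau^{n/2},\qquad\|S^n\|_{L^2\to X}\leq C.
\end{equation}
The transposes of $A_0$ and $S$ are the same operators formed with $\Delta_-$, so they satisfy the same bounds. Set
\[
A=A_0\sum_{j=0}^{2n-1}S^j,\qquad G_+=A+G^1S^{2n}.
\]
Since $\Delta_+A=Id-S^{2n}$, we have $\Delta_+G_+=Id$ on $H^{-1}(\Om)$.

We first factor $G^1S^{2n}$, splitting the symbol symmetrically as in \cite{HabTat}. By Lemma \ref{corrector}, $G^1S^{2n}=Y_1Z_1^t+Y_2Z_2^t$, where
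\begin{align*}
Y_1&=\sum_m\cB|p|^{-1/2}\Pi_m,&Z_1&=\sum_m(S^t)^{2n}\,\frac{|p|^{1/2}}{\overline p}\,\Pi_m,\\
Y_2&=\tau\cB G^0\Pi_\infty S^n,&Z_2&=\tau^{-1}(S^t)^n.
\end{align*}
The first two operators act on $L^2(M_L)$ and the last two on $L^2(\Om)$. By \eqref{low}, Lemma \ref{corrector} and the bounds for $S^t$, the $m$-th term of $Y_1$ or $Z_1$ has norm at most
\[
C(m/\tau)^{1/2}\tau^{(n-2)/2}\ \text{ into }L^\infty,\qquad C(\tau/m)^{1/2}\ \text{ into }H^1.
\]
Summing the first bound shows that $Y_1$ and $Z_1$ are spread. Splitting the sums at $m=\delta^2\tau$ and applying Lemma \ref{spread}(d) shows that they are faint. By \eqref{high}, \eqref{resolvent} and \eqref{smoothing}, $Y_2$ and $Z_2$ are spread and uniformly bounded into $H^1$. So they are faint too.

It remains to treat $D=A-\Delta_D^{-1}$. By \eqref{resolvent}, $A:H^{-1}\to H^1_\tau$ is uniformly bounded. Hence
\[
\Delta D=-S^{2n}+(2\tau\partial_1+\tau^2)A
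\]
has norm at most $C\tau$ from $H^{-1}$ to $L^2$. The same is true of $\Delta D^t$. Let $\Pi$ be the spectral projection of $\Delta_D$ onto $[0,\kappa^2\tau^2]$. It follows that $(Id-\Pi)D$ and $D(Id-\Pi)$ have norm at most $C/\kappa$ from $H^{-1}$ to $H^1_0$, with $C$ independent of $\kappa$. Fix $\kappa$ so large that
\[
R_+=\Delta_D^{-1}+D-\Pi D\Pi
\]
is within $\epsilon$ of $\Delta_D^{-1}$. We have $\Pi D\Pi=Y_3Z_3^t$ with
\[
Z_3=\Pi\Delta_D^{-1/2},\qquad Y_3=Z_3\,\Delta_D^{1/2}D\Delta_D^{1/2}.
\]
Here $\Delta_D^{1/2}D\Delta_D^{1/2}$ is uniformly bounded on $L^2(\Om)$, and $Z_3:L^2\to H^1_0$ has norm at most one. By the usual bound for the Dirichlet heat kernel, the squares of the normalized eigenfunctions with eigenvalue at most $\lambda^2$ sum pointwise to at most $C\lambda^n$. A dyadic summation, using $n\geq3$, gives $|Z_3|^2\leq C(\kappa\tau)^{n-2}$. So $Y_3$ and $Z_3$ are faint by Lemma \ref{spread}(d).

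Finally, let $Y_+=(Y_1,Y_2,Y_3)$ and $Z_+=(Z_1,Z_2,Z_3)$, acting on the direct sum of the three $L^2$ spaces. The ranges of $Y_3$ and of each $Z_i$ lie in $H^1_0(\Om)$. Those of $Y_1$ and $Y_2$ lie in the range of $\cB$. This gives the boundary conditions.\qed

\section{Complex Geometrical Optics}\label{cgo}

\subsection{Harmonic Solutions}
Fix a width $\ell\geq1$ and let $\cW=\cW_\tau\subset L^2(M_0)$ be the span of the $e_j$ with $|\lambda_j-\tau|\leq\ell$. Constants may now depend on $\ell$. For $\phi\in\cW$ put
\[
U^0_\pm\phi=e^{\pm y_1(P-\tau)}\phi.
\]
These functions solve $\Delta_\pm U^0_\pm\phi=0$ on all of $M$. The families $U^0_\pm$ are uniformly bounded into $L^2(M_L)$. By \eqref{weyl} they are spread, and $\dim\cW\leq C\tau^{n-2}$.

\begin{lemma}\label{free}
There are families $U_\pm:\cW\to C^1(\overline\Om)$ such that $\Delta_\pm U_\pm\phi=0$ in $\Om$, the trace of $U_\pm\phi$ vanishes near $\Gamma_\pm$, and $U_\pm-U_\pm^0$ is faint.
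\end{lemma}

\begin{proof}
Let $U_+=\cB U^0_+$. Lemma \ref{corrector} gives the equation and the boundary condition. Lemma \ref{layer} with $m=1$ gives $\|\cK U^0_+\phi\|_X\leq C\tau^{1/2}\|\phi\|$. By \eqref{defB} and the $L^\infty$ bound for $G^1$,
\[
|U_+-U_+^0|(y)\leq C\tau^{(n-2)/2}\big(e^{-c_0\tau\operatorname{dist}(y,\partial\Om)}+\tau^{-1/2}\log\tau\big).
\]
Now apply Lemma \ref{spread}(c). The other sign is symmetric.
\end{proof}

\subsection{Solutions with a Potential}
Let $q$ be well posed, and let $R$ be $R_\pm$ or $R_\pm^t$. If $\epsilon\leq\frac12$ in Proposition \ref{green}, then $R:H^{-1}\to H^1_0$ is invertible and $\|R^{-1}-\Delta_D\|\leq2\epsilon$. Hence, for $\epsilon$ small depending on $q$,
\begin{equation}\label{inverse}
(R^{-1}+q)^{-1}:V_q'\to V_q\quad\text{exists and is bounded uniformly in }\tau.
\end{equation}
We fix such an $\epsilon$ for the potentials under consideration. When a vector depends linearly on $\phi$, we call it negligible or tame if the corresponding linear map is.

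\begin{prop}\label{CGO}
Let $q$ be a well posed potential. There is a subspace $\cW'\subset\cW$ of codimension $o(\tau^{n-2})$, and there are $u^\flat\in C^1(\overline\Om)$ and $u^\sharp\in V_q$, linear in $\phi\in\cW'$, such that $u=u^\flat+u^\sharp$ has the following properties.
\begin{enumerate}
\item[(a)] $\cE_q(e^{\tau y_1}u,v)=0$ for all $v\in V_q$, and the trace of $u^\flat$ vanishes near $\Gamma_+$.
\item[(b)] $u^\sharp$ is negligible in $V_q$, and $\Delta_+u$ is negligible in $H^{-1}$.
\item[(c)] For every potential $q'$, $u^\flat-U^0_+\phi$ is negligible in $L^2(|q'|)$ and $q'u^\flat$ is negligible in $V_{q'}'$.
\end{enumerate}
\end{prop}

\begin{proof}
We drop the subscript $+$ from $G$, $R$, $U$, $Y$ and $Z$. For $v\in C^1(\overline\Om)$ put
\[
Jv=-(R^{-1}+q)^{-1}(qv)\in V_q,\qquad Tv=-R^{-1}Jv\in H^{-1}.
\]
Then $Tv=q(v+Jv)$ as functionals on $V_q$. By Lemma \ref{spread}(b) and \eqref{inverse}, $JU$ and $JY$ are negligible into $V_q$. So $U+JU$ and $Y+JY$ are tame into $L^2(|q|)$. The range of $Z$ lies in $V_q$, and therefore $Z^tTv=Z^t\big(q(v+Jv)\big)$. Since $Z$ is faint, Lemma \ref{spread}(a) shows that $Z^tTU$ and $Z^tTY$ are negligible.

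Write $Z^tTY=N'+N''$ with $\|N'\|\leq\frac12$ and $\operatorname{rank}N''=o(\tau^{n-2})$. Define
\[
\alpha=(Id+N')^{-1}Z^tTU\phi,\qquad\cW'=\{\phi\in\cW\mid N''\alpha=0\}.
\]
Then $\alpha$ is negligible and $\cW'$ has codimension $o(\tau^{n-2})$. For $\phi\in\cW'$ let
\[
u^\flat=U\phi-Y\alpha,\qquad u^\sharp=Ju^\flat,\qquad F=Tu^\flat.
\]
We have $(Id+Z^tTY)\alpha=Z^tTU\phi$, which says that $\alpha=Z^tF$. Also $u^\sharp=-RF$. Hence $u=U\phi-GF$ and $\Delta_+u=-F$. As $F=qu$ on $V_q$, this proves (a). Part (b) follows from $u^\sharp=JU\phi-JY\alpha$ and $F=-R^{-1}u^\sharp$. Part (c) follows from Lemmas \ref{spread} and \ref{free}.
\end{proof}

\section{Proofs of the Main Results}\label{proofs}

Let $q_1,q_2$ be well posed potentials which satisfy \eqref{data} on a subspace of finite codimension, and put $q=q_1-q_2$. For a potential $q'$, let $Q_\tau(q')=(U^0_-)^tq'U_+^0$. This is the operator on $\cW_\tau$ with matrix
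\[
Q_{jk}(q')=\int_\Om e^{(\lambda_k-\lambda_j)y_1}e_j(y')e_k(y')\,dq'(y).
\]
By \eqref{hs} it is a product of two Hilbert-Schmidt operators, and its trace norm satisfies
\begin{equation}\label{tracebound}
\|Q_\tau(q')\|_{\tr}\leq C\tau^{n-2}|q'|(\Om).
\end{equation}

\subsection{Comparing the Two Solutions}
The usual identity $\int u_1u_2\,dq=0$ is not available, because a solution for $q_1$ need not lie in $L^2(|q_2|)$. We use instead an integral equation, in the spirit of Nachman-Street \cite{NacStr}, in which each solution meets only its own potential.

\begin{prop}\label{negligible}
For every width $\ell$, the family $Q_\tau(q)$ is negligible.
\end{prop}

\begin{proof}
Let $u_1=u^\flat+u_1^\sharp$ be given by Proposition \ref{CGO} for $q_1$, and put $f=e^{\tau y_1}u^\flat\mid_{\partial\Om}\in C_0^1(\Gamma_D)$. Let $e^{\tau y_1}u_2$ solve the Dirichlet problem for $q_2$ with data $f$. Thus $u_2=u^\flat+u_2^\sharp$ with $u_2^\sharp\in V_{q_2}$. Set
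\[
w=u_2-u_1=u_2^\sharp-u_1^\sharp\in H^1_0,\qquad F_i=-\Delta_+u_i\in H^{-1}.
\]
Then $F_i=q_iu_i$ on $V_{q_i}$.

The form of $\Lambda_{q_1}-\Lambda_{q_2}$ has finite rank on $C_0^\infty(\Gamma_D)\times C_0^\infty(\Gamma_N)$. By continuity it has the same rank on $C_0^1(\Gamma_D)\times C_0^1(\Gamma_N)$. After imposing a bounded number of further linear conditions on $\cW'$, we may therefore assume that $(\Lambda_{q_1}-\Lambda_{q_2})f$ annihilates $C_0^1(\Gamma_N)$. Write $\cL(w,v)=\int_\Om g\big(d(e^{\tau y_1}w),d(e^{-\tau y_1}v)\big)\,dV$. If $v\in C^1(\overline\Om)$ has trace vanishing near $\Gamma_-$, we obtain
\begin{equation}\label{identity}
\cL(w,v)=\int u_1v\,dq_1-\int u_2v\,dq_2.
\end{equation}
Also $\cL(w,v)=\langle F_1-F_2,v\rangle$ for $v\in H^1_0$, and $\cL(w,v)=\langle w,\Delta_-v\rangle$ for $v\in H^1$.

Apply these three identities to $v=G_-\chi=R_-\chi+Y_-Z_-^t\chi$ and its two summands, where $\chi\in C_0^\infty(\Om)$. The result is
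\begin{equation}\label{representation}
w=R_-^t(F_1-F_2)+Z_-b,\qquad b=Y_-^t(q_1u_1)-Y_-^t(q_2u_2).
\end{equation}
Let $u'=u_2^\sharp-Z_-b\in V_{q_2}$, so that $u_2=u^\flat+Z_-b+u'$. By \eqref{representation}, $u'=u_1^\sharp+R_-^t(F_1-F_2)$. Applying $(R_-^t)^{-1}$ and restricting to $V_{q_2}$ gives
\[
\big((R_-^t)^{-1}+q_2\big)u'=(R_-^t)^{-1}u_1^\sharp+F_1-q_2u^\flat-q_2Z_-b.
\]
The first three terms on the right are negligible in $V_{q_2}'$ by Proposition \ref{CGO}. The operator $q_2Z_-$ is negligible by Lemma \ref{spread}(b). Using \eqref{inverse}, Proposition \ref{CGO}(c) and the faintness of $Z_-$, we conclude that
\[
u_2-U^0_+\phi=N_1\phi+N_2b,
\]
with $N_1$ and $N_2$ negligible into $L^2(|q_2|)$.

Insert this into the formula for $b$. Since $Y_-$ is faint, $u_1$ is tame in $L^2(|q_1|)$ and $U^0_+$ is spread, we get $b=N_3\phi+N_4b$ with $N_3$ and $N_4$ negligible. By (N4), $b$ is negligible. Therefore
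\begin{equation}\label{close}
u_i-U^0_+\phi\ \text{ is negligible in }L^2(|q_i|),\qquad i=1,2.
\end{equation}

Finally take $v$ in the range of $U_-$ in \eqref{identity}. The left side vanishes, so $U_-^t(q_1u_1)=U_-^t(q_2u_2)$. On the other hand,
\[
U_-^t(q_iu_i)-Q_\tau(q_i)\phi=U_-^t\big(q_i(u_i-U^0_+\phi)\big)+(U_--U_-^0)^t(q_iU_+^0\phi)
\]
is negligible by \eqref{close} and Lemmas \ref{spread}(a) and \ref{free}. So $Q_\tau(q)$ is negligible on $\cW'$. Since $\cW'$ has codimension $o(\tau^{n-2})$, it is negligible on $\cW$.
\end{proof}

\subsection{A Trace Formula}
Let $\Phi_t$ be the geodesic flow on the unit sphere bundle $SM_0$, which we identify with $S^*M_0$.

\begin{prop}\label{trace}
Suppose that $q$ is a limit in total variation of potentials $q'$ such that, for every width $\ell$,
\begin{equation}\label{uniform}
\|Q_\tau(q')\|_{\HS}^2=O(\tau^{n-2}).
\end{equation}
Then for all $\beta\in C^\infty(SM_0)$ and all $a(\zeta)=e^{\zeta^2+\lambda\zeta}$ with $\lambda\in\R$,
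\begin{equation}\label{ray}
\int_\Om\int_\R\int_{S_{y'}M_0}a(y_1+it)\,\beta(\Phi_{-t}\rho)\,d\rho\,dt\,dq(y)=0.
\end{equation}
\end{prop}

\begin{proof}
We first pass from ranks to traces, as in \cite{CJLT}. Let $\delta>0$ and choose $q'$ as in \eqref{uniform} with $|q-q'|(\Om)<\delta$. By Proposition \ref{negligible} there is an orthogonal projection $E$ on $\cW$, of rank $o(\tau^{n-2})$, with $\|Q_\tau(q)(Id-E)\|\leq\delta$. Then
\[
\|Q_\tau(q)\|_{\tr}\leq\delta\dim\cW+(\operatorname{rank}E)^{1/2}\|Q_\tau(q')\|_{\HS}+\|Q_\tau(q-q')\|_{\tr}.
\]
By \eqref{tracebound} the right side is at most $(C\delta+o(1))\tau^{n-2}$. Hence
\begin{equation}\label{smalltrace}
\|Q_\tau(q)\|_{\tr}=o(\tau^{n-2}).
\end{equation}

For the moment let $a(\zeta)=\frac1{2\pi}\int\psi(x)e^{x\zeta}dx$ with $\psi\in C_0^\infty(\R)$. Then $a(y_1+it)$ decays rapidly in $t$, uniformly for $y_1\in[0,L]$, and
\begin{equation}\label{fourier}
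\psi(x)e^{xy_1}=\int a(y_1+it)e^{-itx}\,dt.
\end{equation}
Choose $\ell$ with $\operatorname{supp}\psi\subset[1-\ell,\ell-1]$. Let $B$ be a classical $\Psi$DO of order zero on $M_0$ with principal symbol $\beta$, and let $0\neq\chi\in C_0^\infty((1,2))$ be real. With $(\cdot,\cdot)$ the Hermitian product of $L^2(M_0)$, put
\[
\Theta_h=h^{n-1}\sum_{j,k}\chi(h\lambda_j)\chi(h\lambda_k)\,\psi(\lambda_k-\lambda_j)\,Q_{jk}(q)\,(Be_j,e_k).
\]
For an integer $\tau$, the terms with $\tau-1<\lambda_k\leq\tau$ involve only $e_j,e_k\in\cW_\tau$. By \eqref{fourier} at $y_1=0$, they sum to
\[
h^{n-1}\int a(it)\operatorname{Tr}\Big({\bf 1}_{(\tau-1,\tau]}(P)\,\chi(hP)B\chi(hP)\,e^{itP}Q_\tau(q)e^{-itP}\Big)\,dt.
\]
This is at most $Ch^{n-1}\|Q_\tau(q)\|_{\tr}$ in modulus. Only $1/h\leq\tau\leq2/h+1$ contribute, so \eqref{smalltrace} gives $\Theta_h\to0$ as $h\to0$.

We now compute the limit in another way. Let $\delta^h_{y'}=\sum_j\chi(h\lambda_j)e_j(y')e_j$. By \eqref{fourier},
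\[
\Theta_h=\int_\Om\int_\R a(y_1+it)\,h^{n-1}\big(B_t\delta^h_{y'},\delta^h_{y'}\big)\,dt\,dq(y),\qquad B_t=e^{-itP}Be^{itP}.
\]
By \eqref{weyl}, $h^{n-1}(B_t\delta^h_{y'},\delta^h_{y'})$ is bounded uniformly in $h$, $t$ and $y'$. For fixed $t$, Egorov's theorem says that $B_t$ is a classical $\Psi$DO with principal symbol $\beta\circ\Phi_{-t}$. The inner product is the value at $(y',y')$ of the kernel of $\chi(hP)B_t\chi(hP)$. This is a semiclassical $\Psi$DO with compactly supported principal symbol $\chi(|\xi'|)^2\,\beta\circ\Phi_{-t}(y',\xi'/|\xi'|)$ (see \cite[Chapter 14]{Zwo}). Therefore
\[
h^{n-1}\big(B_t\delta^h_{y'},\delta^h_{y'}\big)\longrightarrow c_\chi\int_{S_{y'}M_0}\beta(\Phi_{-t}\rho)\,d\rho
\]
for every $y'$, with a constant $c_\chi>0$. Dominated convergence proves \eqref{ray} for this $a$.

The function $e^{\zeta^2+\lambda\zeta}$ corresponds to $\psi(x)=\sqrt\pi\,e^{-(x-\lambda)^2/4}$. We can approximate it by cutoffs $\psi_k\in C_0^\infty(\R)$ so that $\psi_ke^{xy_1}\to\psi e^{xy_1}$ in the Schwartz space, uniformly for $y_1\in[0,L]$. Then \eqref{ray} passes to the limit.
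\end{proof}

\subsection{Proof of Theorem \ref{main}}
If $q'\in L^\infty(\Om)$, then $Q_\tau(q')$ is uniformly bounded on a space of dimension $O(\tau^{n-2})$, so \eqref{uniform} holds. Thus Proposition \ref{trace} applies to $q\in L^1(\Om)$. Extend $q$ by zero, and for $\rho\in SM_0$ put
\[
q_\rho(\zeta)=q(y_1,\gamma_\rho(t)),\qquad\zeta=y_1+it.
\]
The flow preserves Liouville measure, so $e^{\zeta^2}q_\rho\in L^1(\mathbb C)$ for almost every $\rho$. Replace $\rho$ by $\Phi_t\rho$ in \eqref{ray} and let $\beta$ vary. For almost every $\rho$ we get
\[
\int q_\rho(\zeta)\,e^{\zeta^2+\lambda\zeta}\,dy_1dt=0,
\]
first for all rational $\lambda$ and then, by continuity, for all real $\lambda$.

This integral runs along a complete geodesic of $M_0$, which may return to $\Om_0$. To isolate one segment, consider
\[
H(\zeta_0)=\int\frac{q_\rho(\zeta)e^{\zeta^2}}{\zeta_0-\zeta}\,dy_1dt,
\]
which is holomorphic off the support of $q_\rho$. For $\operatorname{Re}\zeta_0>L$ we have $(\zeta_0-\zeta)^{-1}=\int_0^\infty e^{\lambda(\zeta-\zeta_0)}d\lambda$, so $H(\zeta_0)=0$. Suppose that $\rho$ lies over $\Om_0$ and that $I_\rho=(t_0,t_1)$ is bounded. Since $\overline\Om\subset\R\times\Om_0$, the boundary of the rectangle $[-1,L+1]\times[t_0,t_1]$ misses the support of $q_\rho$. By analytic continuation, $H$ vanishes on this boundary. Integrating $\zeta_0^ke^{-\zeta_0^2}H(\zeta_0)$ around it gives
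\begin{equation}\label{moments}
\int_{I_\rho}\int_\R(y_1+it)^k\,q(y_1,\gamma_\rho(t))\,dy_1dt=0,\qquad k=0,1,2,\dots
\end{equation}

We finish as in \cite{DKLS}. The functions $\varphi_k=\int y_1^kq(y_1,\cdot)\,dy_1$ are integrable and compactly supported in $\Om_0$. If $\varphi_j=0$ for all $j<k$, then \eqref{moments} says that the ray transform of $\varphi_k$ vanishes almost everywhere. Hence $\varphi_k=0$. By induction all the moments vanish, and so $q=0$.\qed

\subsection{Proof of Theorem \ref{euclid}}
Choose a small ball $B_0$ about the given pole such that the hypotheses hold for every $z_0\in B_0$. We may also choose a nonempty open set $\Xi\subset\R^n$ such that $(z-z_0)\cdot\xi\geq1$ for all $z\in\overline\Om$, $z_0\in B_0$ and $\xi\in\Xi$. The coordinates $z=z_0+e^{y_1}y'$ put us in the CTA setting with $M_0=S^{n-1}$ and $c=e^{2y_1}$. By \eqref{conformal}, $q=q_1-q_2$ becomes $\tilde q=|z-z_0|^{2-n}q$.

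We claim that Proposition \ref{trace} applies to $\tilde q$ for almost every $z_0\in B_0$. Let $K_i$ be given by Lemma \ref{kato} for $q$ and $\delta=1/i$. For $z\neq z'$ in $\Om$, let $\vartheta$ be the angle between $z-z_0$ and $z'-z_0$, and let $d$ be the distance from $z_0$ to the line through $z$ and $z'$. Then
\[
\sin\vartheta=\frac{|z-z'|\,d}{|z-z_0||z'-z_0|},\qquad\int_{B_0}(\sin\vartheta)^{2-n}\,dz_0\leq C|z-z'|^{2-n},
\]
because a line has codimension $n-1>n-2$. By Lemma \ref{kato} and Fubini's theorem, almost every $z_0\in B_0$ satisfies
\[
W_i:=\iint_{K_i\times K_i}(\sin\vartheta)^{2-n}\,d|q|(z)\,d|q|(z')<\infty\qquad\text{for all }i.
\]
The projection onto spherical harmonics of degree $l\geq1$ has a kernel $\mathcal Z_l$ with $|\mathcal Z_l|^2\leq Cl^{n-2}(\sin\vartheta)^{2-n}$, by the classical bound for ultraspherical polynomials \cite[Section 7.33]{Sze}. The space $\cW_\tau$ contains a bounded number of degrees, all comparable to $\tau$. Summing over pairs of them,
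\[
\|Q_\tau({\bf 1}_{K_i}\tilde q)\|_{\HS}^2\leq C\sum_{l,l'}\iint_{K_i\times K_i}|\mathcal Z_l\mathcal Z_{l'}|\,d|q|\,d|q|\leq C\tau^{n-2}W_i.
\]
This proves the claim.

Fix such a $z_0$. Let $\varphi$ be a spherical harmonic of even degree $l$, and let $\beta(\rho)$ be its mean over the great circle $\gamma_\rho$. By rotation invariance, $\int_{S_{y'}M_0}\beta\,d\rho=c_l\varphi(y')$. Pairing with $\overline\varphi$ gives $c_l\|\varphi\|_{L^2}^2=\|\beta\|_{L^2}^2$. So $c_l\neq0$, since $(x_1+ix_3)^l$ has nonzero mean on the unit circle of the $(x_1,x_2)$-plane. Now $\beta$ is invariant under the flow, and $\int e^{(y_1+it)^2}dt=\sqrt\pi$. Hence \eqref{ray} gives
\[
\int_\Om\varphi\Big(\frac{z-z_0}{|z-z_0|}\Big)|z-z_0|^{2-n}\,dq(z)=0.
\]
By density this holds for all even continuous $\varphi$. It then holds for all continuous $\varphi$, because $\overline\Om$ projects into an open hemisphere. Taking $\varphi(y')=(y'\cdot\xi)^{2-n}$ on this projection, we find
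\[
\int_\Om\big((z-z_0)\cdot\xi\big)^{2-n}\,dq(z)=0,\qquad\xi\in\Xi.
\]
By continuity this is true for all $z_0\in B_0$. Differentiating in $z_0$ replaces the exponent $2-n$ by any smaller integer. By the Weierstrass theorem, the push-forward of $q$ under $z\mapsto z\cdot\xi$ is zero. So the entire function $\hat q$ vanishes on $\Xi$, and $q=0$.\qed

\subsection{Proof of Proposition \ref{sharp}}
The definitions of the introduction apply to these nonnegative functions, provided that the extensions $\tilde f$ and $\tilde k$ are chosen to vanish on $\overline B$. Well-posedness holds because $\cE_{q_i}(u,\overline v)$ is the inner product of $V_{q_i}$.

Let $v\in V_{q_i}$. On almost every radius of $B$, the function $v$ is continuous up to $\partial B$ and $\omega(s)|v|^2$ is integrable near $s=0$, where $s$ is the distance to $\partial B$. Since $\omega$ is not integrable there, the trace of $v$ on $\partial B$ is zero.

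Let $u\in H^1(\Om)$ be harmonic in $\Om\setminus\overline B$, equal to $f$ on $\partial\Om$, and zero on $\overline B$. By the previous paragraph, $\cE_{q_i}(u,v)=0$ for all $v\in V_{q_i}$. So $u$ is the solution for both potentials, and $\Lambda_{q_1}=\Lambda_{q_2}$.\qed

\end{document}
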